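\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{cite}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{prop}[teo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diw}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Sing}{Sing}

\title{The classical obstacle problem with concave obstacles:\\ the Lewy--Stampacchia theorem in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

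\begin{document}
\maketitle

\begin{abstract}
We prove that the obstacle problem in a bounded convex domain of $\R^n$, with zero boundary values and a uniformly concave $C^{2,\alpha}$ obstacle, has no singular free boundary points, and that its coincidence set is diffeomorphic to a ball. The result holds for the Dirichlet energy, for the area, and for every analytic elliptic integrand depending on the gradient. It extends to all dimensions the planar theorems of Lewy--Stampacchia and Kinderlehrer. As consequences, the coincidence set of an arbitrary concave obstacle is connected, and the Coulomb equilibrium measure of a smooth uniformly convex potential is supported on a smoothly embedded ball.
\end{abstract}

\section{Introduction}
The obstacle problem describes an elastic membrane which is fixed along its edge and pushed upwards by a solid body. It also governs the equilibrium of charges in an external field; see \cite{Fried,KS,Ser} for these and other applications. Its central question is what the region of contact looks like, and in particular whether the boundary of this region, the free boundary, is smooth.

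The first answer was global. In 1969 Lewy and Stampacchia \cite{LS} proved that, for a strictly concave analytic obstacle in a convex \emph{planar} domain, the coincidence set is simply connected and bounded by an analytic Jordan curve. Kinderlehrer \cite{K71,K73} obtained the corresponding results for minimal surfaces, and non-analytic obstacles were studied by Caffarelli and Rivi\`ere \cite{CR}; see also \cite[Chapters V and VI]{KS}. These works depend on plane topology and on conformal or quasiconformal maps.

In higher dimensions the theory has been mainly local. By the work of Caffarelli \cite{Caf77,Caf98} and of Kinderlehrer and Nirenberg \cite{KN}, the free boundary consists of a smooth part and of a closed set of singular points, at which the coincidence set has density zero. The monotonicity formulae of Weiss \cite{Weiss} and Monneau \cite{Mon} have allowed this description to be carried over to coefficients which are Lipschitz \cite{FGS}, fractional Sobolev \cite{Ger} or H\"older \cite{AF}, and to nonlinear energies \cite{FGerS}. The fine structure of the singular set is studied in \cite{FS}. Singular points are absent for almost every member of a monotone family of solutions if $n\le4$ \cite{FRS}, and the recent preprint \cite{Kim} treats $n=5$. None of these results decides whether a given problem has singular points, or determines the topology of its coincidence set.

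In this paper we answer both questions, in every dimension, in the setting of Lewy and Stampacchia. For $n\geq2$ we minimize
\begin{equation}\label{e:energy}
 \mathcal E(v):=\int_\Om F(\nabla v)\,dx\qquad\text{on}\qquad
 K:=\{v\in\Lip(\overline\Om):\ v\ge\psi\text{ in }\Om,\ v=0\text{ on }\partial\Om\}.
\end{equation}
We always assume $(H1)$ and $(H2)$ below, and we state when $(H3)$ or $(H4)$ is needed.
\begin{itemize}
\item[$(H1)$] $F:\R^n\to\R$ is real analytic and $D^2F>0$ everywhere.
\item[$(H2)$] $\Om\subset\R^n$ is bounded, open and convex. The obstacle $\psi\in C(\overline\Om)$ is concave, negative on $\partial\Om$ and positive somewhere.
\item[$(H3)$] $\psi\in C^{2,\alpha}_{loc}(\Om)$ for some $\alpha\in(0,1)$, and $D^2\psi<0$ in $\Om$.
\item[$(H4)$] $F(\xi)=|\xi|^2$, and $\psi\in C^{1,1}_{loc}(\Om)$ is locally uniformly concave.
\end{itemize}
The main examples are the Dirichlet energy and the area, $F(\xi)=\sqrt{1+|\xi|^2}$. We denote the minimizer by $u$ and set
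\[
 \Lambda_u:=\{u=\psi\},\qquad N_u:=\Om\setminus\Lambda_u,\qquad \Gamma_u:=\partial\Lambda_u=\Reg(u)\cup\Sing(u)
\]
(see Definition \ref{d:reg}). Our main result is the following.

\begin{teo}[Regularity and topology of the coincidence set]\label{t:main}
Assume $(H1)$--$(H3)$. Then $\Sing(u)=\emptyset$. The free boundary $\Gamma_u$ is a compact $C^{1,\beta}$ hypersurface for some $\beta>0$, and $\Lambda_u$ is $C^1$-diffeomorphic to the closed unit ball of $\R^n$. If $\psi$ is $C^\infty$, or analytic, then so is $\Gamma_u$.
\end{teo}

It is proved together with a description of the gradient map, which folds $\Om$ along the free boundary.

\begin{teo}[The gradient map]\label{t:grad}
Assume $(H1)$, $(H2)$ and one of $(H3)$, $(H4)$. At every point of $N_u$ the Hessian $D^2u$ has one positive and $n-1$ negative eigenvalues. Moreover, $\nabla u$ is a diffeomorphism of $N_u$ onto an open subset of $\nabla\psi(\Lambda_u)$.
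\end{teo}

Part of Theorem \ref{t:main} survives for rough obstacles. For the Dirichlet energy, the right-hand side $f=-\Delta\psi$ is assumed in \cite{Ger} to satisfy Dini-type conditions. In item (ii) below it is only measurable and locally bounded between positive constants.

\begin{teo}[Rough obstacles]\label{t:rough}
Assume $(H1)$ and $(H2)$.
\begin{itemize}
\item[(i)] The coincidence set $\Lambda_u$ is connected.
\item[(ii)] If $(H4)$ holds, there is $\theta>0$ such that
\begin{equation}\label{e:thick}
 |\Lambda_u\cap B_r(x)|\ge\theta r^n\qquad\text{for all }x\in\Gamma_u,\ 0<r\le\theta .
\end{equation}
If in addition $\Delta\psi$ is continuous, every blow-up at every free boundary point is a half-space solution. If $\Delta\psi$ is Dini continuous, the whole of $\Gamma_u$ is a $C^1$ hypersurface.
\end{itemize}
\end{teo}

There is also a consequence in potential theory. Let $g(x)=-\log|x|$ if $n=2$ and $g(x)=|x|^{2-n}$ if $n\ge3$. The equilibrium measure of a potential $V$ is the probability measure $\mu$ minimizing $\iint g(x-y)\,d\mu\,d\mu+2\int V\,d\mu$. Regularity of the boundary of its support is a common assumption in work on Coulomb gases and on the related obstacle problem, see for instance \cite{LebS,SS}.

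\begin{cor}\label{c:coulomb}
Let $V\in C^{2,\alpha}_{loc}(\R^n)$ satisfy $D^2V>0$ and $V(x)\to+\infty$ as $|x|\to\infty$. Then the support of the equilibrium measure is diffeomorphic to a closed ball, and all its boundary points are regular. Its boundary is $C^\infty$, or analytic, if $V$ is.
\end{cor}

To our knowledge, for $n\geq3$ even the connectedness of $\Lambda_u$ was not known for the Dirichlet energy and general smooth uniformly concave obstacles. The global results we are aware of require a different structure. Sakaguchi \cite{Sak} proved that the coincidence set is star-shaped for particular classes of obstacles. Convexity of the coincidence set is known for certain problems in which the right-hand side and the boundary values of $u-\psi$ are constant, see \cite{FP,Kaw,DM}.

Let us describe the proof. Suppose that the free boundary is smooth and that $D^2u$ has the signature stated in Theorem \ref{t:grad}. Then $-\nabla u$ preserves orientation in $\Lambda_u$ and reverses it in $N_u$. A degree count shows that
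\[
 R:=(\nabla\psi)^{-1}\circ\nabla u
\]
maps $N_u$ injectively into $\Lambda_u$; it extends to $\Gamma_u$ as the identity. For this particular signature, $\log|\det D^2u|$ obeys a minimum principle, and the concavity of $\psi$ bounds it from below on $\Gamma_u$. Hence $R$ shrinks volumes by at most a fixed factor near $\Gamma_u$. This gives the density estimate \eqref{e:thick} with a constant which does not depend on the smoothness of $\Gamma_u$. The existence of $R$ also gives $|\nabla(u-\psi)|\ge c\dist(\cdot,\Lambda_u)$. We then deform the problem to a radial one. Along the deformation, the first estimate prevents the coincidence set from pinching, and the second prevents new components from appearing.

Several of these ideas have a history. The gradient map is the basic tool of the planar theory \cite{LS,K71,K73}. For harmonic functions, the superharmonicity of $\log|\det D^2u|$ and its use to show that the determinant does not vanish go back to Lewy \cite{Lewy} in dimension three and to Gleason and Wolff \cite{GW}. We give a complete proof of a stronger algebraic inequality (Lemma \ref{l:alg}), whose additional term is what allows us to treat nonlinear energies. Deformation to a radial problem is familiar from the study of convexity of solutions, as in \cite{CF}.

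We comment briefly on the hypotheses. Concavity cannot be replaced by $\Delta\psi<0$, by Schaeffer's examples \cite{Sch}. On the other hand, concavity is not a local restriction: any nonnegative solution of $\Delta w=\chi_{\{w>0\}}$, however singular its free boundary, has the form $u-\psi$ with $\psi=-|x|^2/(2n)$. Thus Theorem \ref{t:main} cannot follow from a local analysis. We do not know whether it remains true for smooth concave obstacles with $\Delta\psi<0$ whose Hessian is allowed to degenerate.

The paper is organized as follows. Section \ref{s:prel} contains two algebraic lemmas. In Section \ref{s:obst} we collect the classical facts that we use. In Section \ref{s:blow} we prove by blow-up that regular free boundaries are stable. Section \ref{s:min} contains the minimum principle, and Section \ref{s:refl} the construction of $R$ and the density estimate. In Section \ref{s:reg} we prove Theorems \ref{t:main}, \ref{t:grad} and \ref{t:rough}(ii). In Section \ref{s:conn} we prove Theorem \ref{t:rough}(i) and Corollary \ref{c:coulomb}.

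\section{Preliminaries: Lorentzian matrices}\label{s:prel}

\begin{defi}
A symmetric $n\times n$ matrix is \emph{Lorentzian} if it has one positive and $n-1$ negative eigenvalues.
\end{defi}

This is an open condition, and an invertible limit of Lorentzian matrices is Lorentzian.

\begin{lem}\label{l:lin}
Let $a$ and $M$ be symmetric matrices with $\kappa I\le a\le\kappa^{-1}I$, $\kappa>0$, and $\Tr(aM)=0$. Suppose that $\langle M\tau,\tau\rangle\le-m|\tau|^2$ for all $\tau$ in some hyperplane, where $m>0$. Then $M$ is Lorentzian and $|\det M|\ge\kappa^2m^n$.
\end{lem}
\begin{proof}
By the min-max principle, $n-1$ eigenvalues $\lambda_1,\dots,\lambda_{n-1}$ of $M$ are at most $-m$. In an orthonormal basis of eigenvectors we have $\sum_i a_{ii}\lambda_i=0$, so $\lambda_n\ge\kappa^2m$.
\end{proof}

For nonzero numbers $\lambda_1,\dots,\lambda_n$ and a fully symmetric tensor $T=(T_{ijk})$ we set
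\begin{equation}\label{e:QS}
 Q(T):=\sum_{i,j,k}\frac{T_{ijk}^2}{\lambda_i\lambda_j},\qquad
 S_k(T):=\sum_i\frac{T_{iik}}{\lambda_i}-2\,\frac{T_{kkk}}{\lambda_k}.
\end{equation}

\begin{lem}\label{l:alg}
Suppose that $\sum_i\lambda_i=0$ and that exactly one $\lambda_i$ is positive. If $\sum_iT_{iik}=0$ for every $k$, then
\[
 Q(T)\ge\frac1{n^2}\sum_kS_k(T)^2 .
\]
\end{lem}
\begin{proof}
For three distinct indices, the total coefficient of $T_{ijk}^2$ in $Q(T)$ is
\[
 2\,\frac{\lambda_i+\lambda_j+\lambda_k}{\lambda_i\lambda_j\lambda_k}.
\]
If the three numbers are negative, so are the numerator and the denominator. If one of them is positive, the numerator is nonnegative and the denominator is positive. We may therefore discard these terms, and we get $Q(T)\ge\sum_kQ_k$, where for fixed $k$ we write $y_i:=T_{iik}/\lambda_i$ and
\[
 Q_k:=y_k^2+\sum_{i\ne k}\Big(1+\frac{2\lambda_i}{\lambda_k}\Big)y_i^2 .
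\]
In this notation $\sum_i\lambda_iy_i=0$ and $S_k=\sum_{i\ne k}y_i-y_k$. We show that $S_k^2\le n^2Q_k$. If $n=2$ both sides vanish, so let $n\geq3$.

\emph{Case $\lambda_k>0$.} Let $i,j$ range over the indices different from $k$, and put $t_i:=-\lambda_i/\lambda_k>0$. Then $\sum t_i=1$ and $y_k=\sum t_iy_i$. Since $(1-t_i)^2\ge\sum_{j\ne i}t_j^2$,
\[
 Q_k=\sum_i(1-t_i)^2y_i^2+2\sum_{i<j}t_it_jy_iy_j\ge\sum_{i<j}(t_jy_i+t_iy_j)^2 .
\]
As $\sum_{i<j}(t_jy_i+t_iy_j)=\sum_i(1-t_i)y_i=S_k$, the claim follows from the Cauchy--Schwarz inequality.

\emph{Case $\lambda_k<0$.} Let $\lambda_p$ be the positive number, and let $i,j$ range over the set $J$ of the $n-2$ indices different from $k$ and $p$. Put
\[
 t_j:=\lambda_j/\lambda_k>0,\qquad z_j:=y_j-y_p,\qquad Z:=\sum_jt_jz_j,\qquad \xi_j:=y_j+t_jz_j .
\]
Since $\lambda_p/\lambda_k=-1-\sum t_j$, the constraint reads $y_k=y_p-Z$. Hence $S_k=\sum\xi_j$ and
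\begin{align*}
 Q_k&=y_k^2-y_p^2+\sum_jy_j^2+2\sum_jt_j(y_j^2-y_p^2)\\
 &=Z^2+\sum_jy_j^2+2\sum_jt_jz_jy_j
 =\sum_j\xi_j^2+\sum_{i\ne j}t_iz_i\,t_jz_j .
\end{align*}
Now $t_jz_j=\mu_j\eta_j$, where $\eta_j:=\xi_j-y_p$ and $\mu_j:=t_j/(1+t_j)\in(0,1)$. For fixed $\eta$, the expression $\sum_{i\ne j}\mu_i\mu_j\eta_i\eta_j$ is affine in each $\mu_j$. Its minimum on $[0,1]^J$ is therefore attained at the indicator function of some set $I\subset J$, and
\begin{align*}
 \sum_{i\ne j}\mu_i\mu_j\eta_i\eta_j
 &\ge\Big(\sum_{j\in I}\eta_j\Big)^2-\sum_{j\in I}\eta_j^2
 \ge-\min_{c\in\R}\sum_{j\in I}(\eta_j-c)^2\\
 &\ge-\min_{c\in\R}\sum_{j\in J}(\xi_j-c)^2=\frac{S_k^2}{n-2}-\sum_{j\in J}\xi_j^2 .
\end{align*}
Thus $Q_k\ge S_k^2/(n-2)$.
\end{proof}

\section{The obstacle problem with a concave obstacle}\label{s:obst}
A \emph{datum} is a triple $(F,\Om,\psi)$ satisfying $(H1)$ and $(H2)$. The set $\{\psi\ge0\}$ is compact and convex, and $\psi^+$ is Lipschitz. We fix convex open sets $U,U'$ with
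\[
 \{\psi\ge0\}\subset U\Subset U'\Subset\Om,
\]
and we write $w:=u-\psi$. A \emph{supersolution} is a function $v$ with $\diw\nabla F(\nabla v)\le0$ in the sense of distributions. Concave functions are supersolutions, as one sees by mollification.

The following facts are classical. We refer to \cite[Chapter IV]{KS} and \cite{Fried,BK,FGerS} for existence and regularity, and to \cite{Caf77,Caf98} for the growth estimates.

\begin{prop}\label{p:class}
\begin{itemize}
\item[(i)] Problem \eqref{e:energy} has a unique solution $u$, and $\Lip(u)\le\Lip(\psi^+)$. It is the least Lipschitz supersolution which lies above $\psi$ and is nonnegative on $\partial\Om$. It is positive in $\Om$, and $\Lambda_u$ is a nonempty compact subset of $\{\psi>0\}$. In $N_u$ it is analytic and satisfies
\begin{equation}\label{e:pde}
 \sum_{i,j}F_{ij}(\nabla u)\,u_{ij}=0 .
\end{equation}
\item[(ii)] If $-MI\le D^2\psi\le-mI$ in $U'$, with $m>0$, then $\|u\|_{C^{1,1/2}(\overline U)}\le C$ and
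\begin{align}
 |\nabla w|&\le C\dist(\cdot,\Lambda_u)\quad\text{in }U,\label{e:growth}\\
 \sup_{B_r(x)}w&\ge cr^2\quad\text{if }x\in\overline{N_u}\text{ and }B_r(x)\subset U.\label{e:nondeg}
\end{align}
\item[(iii)] If moreover $\|\psi\|_{C^{2,\alpha}(U')}\le M$, then $\|u\|_{C^{1,1}(\overline U)}\le C$.
\end{itemize}
The positive constants $c,C$ depend only on $n,\alpha,m,M,U,U'$, on upper bounds for $\Lip(\psi^+)$ and $\operatorname{diam}\Om$, and on local bounds for $(D^2F)^{-1}$ and the derivatives of $F$.
\end{prop}

Because of the gradient bound in (i), all the equations below are uniformly elliptic. Under $(H3)$ we linearize as in \cite{FGerS}: in $U$,
\begin{equation}\label{e:linear}
 \diw(\A\nabla w)=f\chi_{\{w>0\}},\qquad \A:=\int_0^1D^2F(\nabla\psi+t\nabla w)\,dt,\qquad f:=-\diw\nabla F(\nabla\psi).
\end{equation}
Here $\A$ is Lipschitz, and $f$ is H\"older continuous and bounded below by a positive constant. This is the problem studied in \cite{FGS} and, with rougher coefficients, in \cite{Ger,AF}.

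\begin{defi}\label{d:reg}
A \emph{blow-up} at $x_0\in\Gamma_u$ is a $C^1_{loc}$ limit of $r^{-2}w(x_0+r\,\cdot)$ along a sequence $r\to0$. A \emph{half-space solution} is a function $\frac\gamma2(\langle x,\nu\rangle^+)^2$ with $\gamma>0$ and $|\nu|=1$. We write $x_0\in\Reg(u)$ if some blow-up at $x_0$ is a half-space solution, and $x_0\in\Sing(u)$ otherwise.
\end{defi}

\begin{teo}[\cite{Caf77,KN,FGS,FGerS}]\label{t:caff}
Assume $(H3)$. The set $\Lambda_u$ has density zero at each point of $\Sing(u)$. Near each point of $\Reg(u)$ it is the closed subgraph of a $C^{1,\beta}$ function, in suitable coordinates. If $\psi$ is $C^\infty$ (or analytic), then $\Reg(u)$ is $C^\infty$ (or analytic), and $u|_{N_u}$ is smooth up to $\Reg(u)$.
\end{teo}

We call $\Lambda_u$ \emph{$\theta$-thick} if \eqref{e:thick} holds. By Theorem \ref{t:caff} and the compactness of $\Gamma_u$, under $(H3)$ we have
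\begin{equation}\label{e:equiv}
 \Sing(u)=\emptyset\quad\Longleftrightarrow\quad\Lambda_u\text{ is $\theta$-thick for some }\theta>0,
\end{equation}
and in this case $\Lambda_u$ is a compact $n$-dimensional $C^1$ manifold with boundary.

\begin{lem}\label{l:N}
For every datum, $N_u$ is connected and $\det D^2u\not\equiv0$ in $N_u$.
\end{lem}
\begin{proof}
The set $\Om\setminus\{\psi\ge0\}$ is connected, so it lies in one component of $N_u$. Any other component $V$ is compactly contained in $\Om$, and $u=\psi$ on $\partial V$. Since $u$ is a solution in $V$ and $\psi$ is a supersolution, $u\le\psi$ in $V$, which is absurd.

Let $t\in(0,\min_{\Lambda_u}u)$ be a regular value of $u|_{N_u}$, and let $x$ be a point of $\{u\ge t\}$ farthest from the origin. Then $u(x)=t$, $x\in N_u$, and $\nabla u(x)$ is a negative multiple of $x$. Since $u\le t$ on $\Om\cap\partial B_{|x|}$, we have $\langle D^2u(x)\tau,\tau\rangle\le-|\nabla u(x)||\tau|^2/|x|$ for $\tau\perp x$. By \eqref{e:pde} and Lemma \ref{l:lin}, $\det D^2u(x)\ne0$.
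\end{proof}

\begin{defi}
Data $(F_k,\Om_k,\psi_k)$ \emph{converge} to a datum $(F,\Om,\psi)$ if $F_k\to F$ in $C^\infty_{loc}$, $\overline{\Om_k}\to\overline\Om$ in the Hausdorff distance, and $\psi_k\to\psi$ locally uniformly in $\Om$. They converge \emph{strongly} if, in addition, they satisfy $(H3)$ and on each compact subset of $\Om$ we have, for large $k$, $\|\psi_k\|_{C^{2,\alpha}}\le M$ and $D^2\psi_k\le-mI$, with $\alpha,m,M>0$ independent of $k$.
\end{defi}

We denote by $u_k,w_k,\Lambda_k,N_k,\Gamma_k$ the objects associated with the $k$-th datum, and we freely discard finitely many $k$. By concavity, the sets $\{\psi_k\ge0\}$ lie in a fixed compact subset of $U$, and the functions $\psi_k^+$ are uniformly Lipschitz.

\begin{lem}\label{l:conv}
If the data converge, then $u_k\to u$ uniformly (after extension by zero) and in $C^\infty_{loc}(N_u)$. Every neighbourhood of $\Lambda_u$ contains $\Lambda_k$ for large $k$.

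If they converge strongly, then $w_k\to w$ in $C^1(\overline U)$, and every neighbourhood of $\Gamma_u$ contains $\Gamma_k$ for large $k$. If moreover $\Sing(u)=\emptyset$, then $\Lambda_k\to\Lambda_u$ in the Hausdorff distance.
\end{lem}
\begin{proof}
The $u_k$ are uniformly Lipschitz, and any limit $\bar u$ of a subsequence belongs to $K$. Let $0\le\eta\in C_c^\infty(\Om)$ equal $1$ on $U$. For $\eps>0$, the function $(u-\eps)^++2\eps\eta$ is admissible for the $k$-th problem when $k$ is large. Using lower semicontinuity and then letting $\eps\to0$, we get $\mathcal E(\bar u)\le\mathcal E(u)$. Hence $\bar u=u$. Compact subsets of $N_u$ therefore lie in $N_k$ for large $k$, and interior estimates for \eqref{e:pde} give smooth convergence there.

Under strong convergence, Proposition \ref{p:class}(ii) gives convergence in $C^1(\overline U)$. By \eqref{e:nondeg}, a compact subset of the interior of $\Lambda_u$ does not meet $\overline{N_k}$ for large $k$. The remaining claims follow, because $\Lambda_u$ is the closure of its interior when $\Sing(u)=\emptyset$.
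\end{proof}

\section{The blow-up method: Stability of regular free boundaries}\label{s:blow}
The arguments of this section are adaptations of those of Caffarelli \cite{Caf77,Caf98}. We give them in detail because we need uniformity when the energy and the obstacle vary.

\begin{lem}\label{l:global}
Let $W\ge0$ solve $\diw(\A_0\nabla W)=f_0\chi_{\{W>0\}}$ in $\R^n$, with constant $\A_0>0$ and $f_0>0$. Suppose that $0\in\partial\{W>0\}$, that $W\le C|x|^2$, and that $|\{W=0\}\cap B_r|\ge\theta r^n$ for some $\theta>0$ and all $r>0$. Then $W$ is a half-space solution.
\end{lem}
\begin{proof}
After a linear change of variables, $\A_0=I$ and $f_0=1$. By Weiss' monotonicity formula \cite{Weiss}, subsequential limits of $r^{-2}W(r\,\cdot)$, both as $r\to0$ and as $r\to\infty$, are nonzero $2$-homogeneous solutions. Their zero sets have positive measure, so they are half-space solutions by Caffarelli's classification \cite{Caf98}. The Weiss energy of $W$ thus has the same limit at $0$ and at $\infty$, and is constant. Hence $W$ is $2$-homogeneous and coincides with its blow-up.
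\end{proof}

\begin{lem}\label{l:blow}
Suppose that the data converge strongly and that all $\Lambda_k$ are $\theta$-thick, with the same $\theta$. Let $x_k\in N_k$ satisfy $d_k:=\dist(x_k,\Lambda_k)\to0$, and let $y_k\in\Gamma_k$ be a point nearest to $x_k$. Then, along a subsequence,
\[
 \frac{x_k-y_k}{d_k}\to\nu,\qquad\frac{\nabla w_k(x_k)}{d_k}\to\gamma\nu,\qquad D^2w_k(x_k)\to\gamma\,\nu\otimes\nu
\]
for some unit vector $\nu$ and some $\gamma>0$.
\end{lem}
\begin{proof}
By Proposition \ref{p:class}(iii), along a subsequence $W_k:=d_k^{-2}w_k(y_k+d_k\,\cdot)$ converges in $C^1_{loc}(\R^n)$ to a function $W$ with bounded Hessian, and $(x_k-y_k)/d_k\to\nu$. By \eqref{e:linear}, \eqref{e:nondeg} and thickness, $W$ satisfies the assumptions of Lemma \ref{l:global}. So $W=\frac\gamma2(\langle x,e\rangle^+)^2$ for some unit vector $e$. Since $B_{d_k}(x_k)\subset N_k$, \eqref{e:nondeg} gives $B_1(\nu)\subset\overline{\{W>0\}}$, which forces $e=\nu$. Finally, in $N_k$,
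\begin{equation}\label{e:nondiv}
 \Tr(a_kD^2w_k)=-\Tr(a_kD^2\psi_k),\qquad a_k:=D^2F_k(\nabla u_k).
\end{equation}
The coefficients and the right-hand side are uniformly H\"older continuous in $U$. Schauder estimates give $W_k\to W$ in $C^2(B_{1/2}(\nu))$.
\end{proof}

\begin{prop}\label{p:diffeo}
Suppose that the data converge strongly and that $\Lambda_u$ and all $\Lambda_k$ are $\theta$-thick. Then $\Lambda_k$ is $C^1$-diffeomorphic to $\Lambda_u$ for large $k$.
\end{prop}
\begin{proof}
By Lemma \ref{l:blow} there is $\delta>0$ such that, for large $k$, $\nabla w_k\ne0$ wherever $0<\dist(\cdot,\Lambda_k)\le\delta$. The same holds for $w$ and $\Lambda_u$, by the lemma applied to a constant sequence. Choose $0<\eps<\frac12\min_{\partial U}w$ so small that $\{w\le2\eps\}\cap\overline U$ lies within distance $\delta/2$ of $\Lambda_u$, and put
\[
 E:=\{w\le\eps\}\cap U,\qquad E_k:=\{w_k\le\eps\}\cap U .
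\]
By \eqref{e:equiv} and Lemma \ref{l:conv}, $E_k$ lies within distance $\delta$ of $\Lambda_k$ for large $k$. Since $\eps$ is a regular value of $w|_U$ and $w_k\to w$ in $C^1$, the sets $E_k$ and $E$ are diffeomorphic for large $k$.

It remains to see that $E$ is diffeomorphic to $\Lambda_u$; the same argument applies to $E_k$ and $\Lambda_k$. By Lemma \ref{l:blow} for a constant sequence, the field $\nabla w/|\nabla w|$ on $E\setminus\Lambda_u$ extends continuously to $\Gamma_u$ as the outer unit normal. Let $X$ be a smooth field uniformly close to this extension. Then $X$ is transversal to $\Gamma_u$ and to $\partial E$, and $w$ increases strictly along $X$ in $E\setminus\Lambda_u$. No half-orbit stays in the compact set $\overline{E\setminus\Lambda_u}$: otherwise $w$ would be constant on its limit set, which would then be an invariant subset of $\Gamma_u$, against transversality. The flow of $X$ therefore identifies $\overline{E\setminus\Lambda_u}$ with $\Gamma_u\times[0,1]$. So $E$ is obtained from $\Lambda_u$ by attaching a collar.
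\end{proof}

\begin{prop}\label{p:open}
Suppose that the data converge strongly, that the $\psi_k$ are smooth and bounded in $C^3(\overline U)$, and that $\Sing(u)=\emptyset$. Then there is $\theta>0$ such that $\Lambda_k$ is $\theta$-thick for all large $k$.
\end{prop}
\begin{proof}
Let $\mathcal L_k:=\diw(a_k\nabla\,\cdot)$, with $a_k$ as in \eqref{e:nondiv}. These coefficients are uniformly Lipschitz in $U$. Fix $x_0\in\Gamma_u$. For a unit vector $e$ we have $\mathcal L_k\partial_eu_k=0$ in $N_k$. Together with \eqref{e:nondiv} and $\nabla w(x_0)=0$, this gives constants $c_1,C_1>0$ such that, for $r$ small and then $k$ large,
\[
 |\mathcal L_k\partial_ew_k|\le C_1,\qquad\mathcal L_kw_k\ge c_1,\qquad\mathcal L_k|\cdot-y|^2\le C_1\qquad\text{in }N_k\cap B_{2r}(x_0),
\]
for every $y\in B_r(x_0)$. Set $\sigma:=c_1/(2C_1)$.

Let $P=\frac\gamma2(\langle x,\nu\rangle^+)^2$ be a blow-up at $x_0$. If $\langle e,\nu\rangle\ge\frac12$, then $2\partial_eP-P\ge0$ in $B_2$. We can therefore fix a small $r<\sigma/2$ such that, for all large $k$ and all such $e$,
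\[
 h_k:=2r\,\partial_ew_k-w_k\ge-\sigma r^2\qquad\text{in }B_{2r}(x_0).
\]
Let $y\in N_k\cap B_r(x_0)$. The function $h_k+\sigma|\cdot-y|^2$ is nonnegative on the boundary of $N_k\cap B_r(y)$, because $h_k=0$ on $\Gamma_k$. Inside this set, its image under $\mathcal L_k$ is at most $2rC_1-c_1+\sigma C_1<0$. The minimum principle gives $h_k(y)\ge0$.

Thus $\partial_ew_k\ge0$ in $B_r(x_0)$ whenever $\langle e,\nu\rangle\ge\frac12$. For every $x\in\Gamma_k\cap B_{r/2}(x_0)$, the set $\Lambda_k$ then contains the cone
\[
 \{x-se:\ 0\le s<r/2,\ |e|=1,\ \langle e,\nu\rangle\ge\tfrac12\}.
\]
Finitely many of the balls $B_{r/2}(x_0)$ cover $\Gamma_u$. By Lemma \ref{l:conv} they also cover $\Gamma_k$ for large $k$.
\end{proof}

\section{A minimum principle for the Hessian determinant}\label{s:min}

\begin{prop}\label{p:min}
Let $u$ be a smooth solution of \eqref{e:pde} in an open set, with $|\nabla u|\le\ell$ and $D^2u$ Lorentzian. Put
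\[
 L:=\sum_{i,j}F_{ij}(\nabla u)\,\partial_{ij},\qquad\varphi:=\log|\det D^2u| .
\]
If $F$ is quadratic, then $L\varphi\le0$. In general,
\begin{equation}\label{e:super}
 L\big(\varphi-|D^2u|^2\big)\le C\big(1+|D^2u|^4\big),
\end{equation}
where $C$ depends only on $n$ and on bounds for $(D^2F)^{-1},D^2F,D^3F,D^4F$ in $\overline{B_\ell}$.
\end{prop}
\begin{proof}
We first show that
\begin{equation}\label{e:Lphi}
 L\varphi\le C\big(|D^3u|+|D^2u|^2\big),
\end{equation}
with $C=0$ if $F$ is quadratic. Fix a point. A linear change of variables preserves the form of \eqref{e:pde} and the signature of $D^2u$, and changes $\varphi$ by a constant. After such a change, controlled by the ellipticity bounds, we may assume that at the point $F_{ij}=\delta_{ij}$ and $D^2u=\operatorname{diag}(\lambda_1,\dots,\lambda_n)$. Then $\sum\lambda_i=0$ and, with the notation \eqref{e:QS},
\[
 \varphi_k=\sum_i\frac{u_{iik}}{\lambda_i},\qquad L\varphi=\sum_k\frac{\Delta u_{kk}}{\lambda_k}-Q(D^3u).
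\]
Set $b_k:=\sum_iF_{iik}\lambda_i$. Differentiating \eqref{e:pde} once and twice with respect to $x_k$, we find at the point
\begin{gather}
 \sum_iu_{iik}+\lambda_kb_k=0,\label{e:d1}\\
 \Delta u_{kk}+2\lambda_k\sum_{i,j}F_{ijk}u_{ijk}+\sum_lb_lu_{kkl}+\lambda_k^2\sum_iF_{iikk}\lambda_i=0.\label{e:d2}
\end{gather}
Dividing \eqref{e:d2} by $\lambda_k$ and summing, we obtain
\begin{equation}\label{e:d3}
 L\varphi=-Q(D^3u)-\langle b,\nabla\varphi\rangle-2\sum_{i,j,k}F_{ijk}u_{ijk}-\sum_{i,k}F_{iikk}\lambda_i\lambda_k .
\end{equation}

Define a symmetric tensor $T$ by $T_{kkk}:=u_{kkk}+\lambda_kb_k$, and by $T_{ijk}:=u_{ijk}$ if the three indices are not all equal. By \eqref{e:d1}, Lemma \ref{l:alg} applies to $T$. Writing $q_k:=T_{kkk}/\lambda_k$ and $S:=(S_k(T))_k$, we have
\[
 Q(D^3u)=Q(T)-2\langle b,q\rangle+|b|^2,\qquad S=\nabla\varphi+b-2q .
\]
Consequently
\[
 Q(D^3u)+\langle b,\nabla\varphi\rangle=Q(T)+\langle b,S\rangle\ge\frac{|S|^2}{n^2}-|b||S|\ge-\frac{n^2}4|b|^2 .
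\]
Inserting this in \eqref{e:d3} proves \eqref{e:Lphi}. All the error terms contain a factor $D^3F$ or $D^4F$, so they vanish if $F$ is quadratic.

We return to the original coordinates. Differentiating \eqref{e:pde} twice gives $|Lu_{kl}|\le C(|D^2u||D^3u|+|D^2u|^3)$. By ellipticity and Young's inequality,
\[
 L|D^2u|^2=2\sum_{i,j,k,l}F_{ij}u_{ikl}u_{jkl}+2\sum_{k,l}u_{kl}Lu_{kl}\ge c|D^3u|^2-C|D^2u|^4 .
\]
Subtracting this from \eqref{e:Lphi} yields \eqref{e:super}.
\end{proof}

\section{The gradient map: Reflection and density estimates}\label{s:refl}

\begin{defi}\label{d:good}
A datum is \emph{smooth} if $\partial\Om$ is $C^\infty$ with positive principal curvatures, $\psi\in C^\infty(\overline\Om)$, and $D^2\psi<0$ in $\overline\Om$. A smooth datum is \emph{good} if
\begin{itemize}
\item[(a)] $\Sing(u)=\emptyset$ and $\Lambda_u$ is $C^1$-diffeomorphic to a closed ball;
\item[(b)] $D^2u$ is Lorentzian at every point of $N_u$.
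\end{itemize}
\end{defi}

For a smooth datum, $u$ is smooth up to $\partial\Om$, and $\nabla u\ne0$ there by Hopf's lemma. On the tangent space of $\partial\Om$, the form $D^2u$ equals $-|\nabla u|$ times the second fundamental form. By Lemma \ref{l:lin},
\begin{equation}\label{e:bdry}
 D^2u\text{ is Lorentzian on }\partial\Om .
\end{equation}

\begin{prop}[Reflection]\label{p:refl}
For a good datum, $\nabla u$ is injective on $N_u$ and $\nabla u(N_u)\subset\nabla\psi(\Lambda_u)$. Hence
\[
 R:=(\nabla\psi)^{-1}\circ\nabla u:N_u\to\Lambda_u
\]
is well defined, smooth and injective.
\end{prop}
\begin{proof}
The map $G:=-\nabla u$ is Lipschitz on $\overline\Om$. On $\partial\Om$ it equals $|\nabla u|\,\nu_\Om$, where the outer normal $\nu_\Om:\partial\Om\to\mathbb S^{n-1}$ is an orientation-preserving diffeomorphism. So $G$ maps $\partial\Om$ diffeomorphically onto a radial graph, preserving orientation. The degree $\deg(G,\Om,y)$ is therefore $1$ inside this graph and $0$ outside.

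The set $Z:=G(\partial\Om\cup\Gamma_u)$ is compact and has measure zero. In the interior of $\Lambda_u$, the map $G=-\nabla\psi$ is injective and has positive Jacobian. In $N_u$ its Jacobian is negative, by (b). Thus every $y\notin Z$ is a regular value, and
\[
 0\le\deg(G,\Om,y)=\chi_{G(\Lambda_u)}(y)-\#\{x\in N_u:\ G(x)=y\}.
\]
Now $G|_{N_u}$ is an open map. If it took some value twice, it would take every nearby value at least twice, contradicting this inequality. Similarly, the open set $G(N_u)\setminus G(\Lambda_u)$ is contained in $Z$, so it is empty. Finally, $\nabla\psi$ is a diffeomorphism of $\Om$ onto its image, because $\Om$ is convex and $D^2\psi<0$.
\end{proof}

The next proposition is the main estimate. Its constants do not depend on the regularity of $\Gamma_k$ or of $\partial\Om_k$.

\begin{prop}\label{p:closed}
Let good data $(F_k,\Om_k,\psi_k)$ converge to a datum $(F,\Om,\psi)$. Assume one of the following:
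\begin{itemize}
\item[(A)] the convergence is strong;
\item[(B)] $F_k(\xi)=|\xi|^2$ and $-MI\le D^2\psi_k\le-mI$ in $U'$, with $m,M>0$ independent of $k$.
\end{itemize}
Then the conclusions of Theorem \ref{t:grad} hold for $u$. Moreover, there is $\theta>0$ such that $\Lambda_u$ and all $\Lambda_k$, for large $k$, are $\theta$-thick.
\end{prop}
\begin{proof}
In both cases $-MI\le D^2\psi_k\le-mI$ in $U'$ for some $m,M>0$, and $w_k\to w$ in $C^1(\overline U)$. Put
\[
 J_k:=\det D^2u_k,\qquad J:=\det D^2u,\qquad\Phi_k:=\log|J_k|-|D^2u_k|^2,
\]
and let $L_k$ be the operator of Proposition \ref{p:min} for $u_k$. Below, $c$ and $C$ are positive constants independent of $k$.

\medskip\noindent\emph{Step 1: $D^2u$ is Lorentzian in $N_u$.}
Since $u_k\to u$ in $C^\infty_{loc}(N_u)$, it suffices to show that $J$ does not vanish. Suppose that $J(x_0)=0$ for some $x_0\in N_u$. The function $J$ is analytic, so by Lemma \ref{l:N} it vanishes to finite order at $x_0$. There are thus a unit vector $e$ and an integer $j\ge1$ with $\partial_e^jJ(x_0)\ne0$. In a small ball $B\Subset N_u$ centred at $x_0$ we then have $|\partial_e^jJ_k|\ge c$ for large $k$.

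We use the elementary sublevel set estimate (see \cite{CCW}): if $|h^{(j)}|\ge c$ on an interval, then the subset where $|h|\le s$ has length at most $C_j(s/c)^{1/j}$. Applied on the lines parallel to $e$, it gives
\[
 |\{x\in B:\ |J_k(x)|\le s\}|\le Cs^{1/j}\qquad\text{for all }s>0 .
\]
The Hessians $D^2u_k$ are uniformly bounded in $B$. Hence $\|\Phi_k\|_{L^1(B)}\le C$, and $L_k\Phi_k\le C$ in $B$ by \eqref{e:super}. The local maximum principle \cite[Theorem 9.20]{GT}, applied to $-\Phi_k$, gives $\Phi_k(x_0)\ge-C$. This contradicts $J_k(x_0)\to0$.

\medskip\noindent\emph{Step 2: $|J_k|\ge c$ in $U\cap N_k$.}
The boundary of $U\cap N_k$ is $\partial U\cup\Gamma_k$. On the compact set $\partial U\subset N_u$ we have $|J_k|\ge c$ by Step 1. By Theorem \ref{t:caff}, $\Gamma_k$ is smooth and $u_k|_{N_k}$ is smooth up to $\Gamma_k$. Since $\nabla w_k=0$ on $\Gamma_k$, the one-sided Hessian satisfies
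\[
 \langle D^2u_k\,\tau,\tau\rangle=\langle D^2\psi_k\,\tau,\tau\rangle\le-m|\tau|^2\qquad\text{for }\tau\text{ tangent to }\Gamma_k .
\]
Lemma \ref{l:lin} gives $|J_k|\ge c$ on $\Gamma_k$.

In case (B), $\log|J_k|$ is superharmonic and the claim follows. In case (A), $|D^2u_k|\le C$ in $U\cap N_k$ by Proposition \ref{p:class}(iii). So $L_k\Phi_k\le C$ in $U\cap N_k$ and $\Phi_k\ge-C$ on its boundary. For a large constant $C'$ we have $L_k(\Phi_k-C'|x|^2)\le0$, and the minimum principle gives $\Phi_k\ge-C$ in $U\cap N_k$.

\medskip\noindent\emph{Step 3: density of $\Lambda_k$.}
Let $R_k$ be the map of Proposition \ref{p:refl}, and let $x\in U\cap N_k$. Both $x$ and $R_k(x)$ lie in the convex set $U$. Uniform concavity and \eqref{e:growth} give
\begin{equation}\label{e:move}
 m\,|R_k(x)-x|\le|\nabla\psi_k(R_k(x))-\nabla\psi_k(x)|=|\nabla w_k(x)|\le C\dist(x,\Lambda_k).
\end{equation}
By Step 2,
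\[
 |\det DR_k(x)|=\frac{|J_k(x)|}{|\det D^2\psi_k(R_k(x))|}\ge c .
\]
There is $r_0>0$, independent of $k$, such that $B_{r_0}(x_0)\subset U$ for all $x_0\in\Lambda_k$. For such $x_0$ and $r\le r_0$, \eqref{e:move} shows that $R_k$ maps $N_k\cap B_r(x_0)$ into $\Lambda_k\cap B_{Cr}(x_0)$, with $C\geq1$. As $R_k$ is injective,
\[
 |B_r|=|\Lambda_k\cap B_r(x_0)|+|N_k\cap B_r(x_0)|\le(1+c^{-1})\,|\Lambda_k\cap B_{Cr}(x_0)| .
\]
Hence, for some $\theta>0$ independent of $k$,
\begin{equation}\label{e:densk}
 |\Lambda_k\cap B_r(x_0)|\ge\theta r^n\qquad\text{for all }x_0\in\Lambda_k,\ 0<r\le\theta .
\end{equation}

\medskip\noindent\emph{Step 4: passage to the limit.}
Since $R_k$ takes values in $\Lambda_k$, \eqref{e:move} also gives
\[
 m\dist(\cdot,\Lambda_k)\le|\nabla w_k|\qquad\text{in }U .
\]
If $x_0\in\Lambda_u$, then $\nabla w_k(x_0)\to\nabla w(x_0)=0$, so there are points $x_k\in\Lambda_k$ converging to $x_0$. Every neighbourhood of $\Lambda_u\cap\overline{B_r(x_0)}$ contains $\Lambda_k\cap B_r(x_k)$ for large $k$. Thus \eqref{e:densk} shows that $\Lambda_u$ is $\theta$-thick.

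For $x\in N_u$ we have $\nabla u(x)=\lim_k\nabla\psi_k(R_k(x))\in\nabla\psi(\Lambda_u)$. By Step 1, $\nabla u$ is a local diffeomorphism of $N_u$. If it took the same value at two points, then $\nabla u_k$ would take this value near each of them for large $k$. This is excluded by Proposition \ref{p:refl}.
\end{proof}

\section{Regularity of the free boundary}\label{s:reg}

\begin{prop}\label{p:good}
Every smooth datum is good.
\end{prop}
\begin{proof}
Let $(F,\Om,\psi)$ be smooth. We place the origin at the maximum point of $\psi$ and fix a ball $B_\rho\Subset\Om$. For $t\in[0,1]$ set
\[
 F_t(\xi):=(1-t)|\xi|^2+tF(\xi),\qquad\Om_t:=(1-t)B_\rho+t\Om\subset\Om,\qquad\zeta_t(x):=t\psi(x)-(1-t)|x|^2 .
\]
The support function of $\Om_t$ is affine in $t$. Hence the boundaries $\partial\Om_t$ form a smooth family of hypersurfaces with positive principal curvatures. The functions $\zeta_t$ are uniformly concave, with maximum at the origin. Define
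\[
 \psi_t:=\zeta_t-s\,\zeta_t(0)-(1-s)\max_{\partial\Om_t}\zeta_t,
\]
where $s\in(0,1)$ is chosen so that $\psi_1=\psi$. Then $\psi_t(0)>0$ and $\psi_t<0$ on $\partial\Om_t$. So each $(F_t,\Om_t,\psi_t)$ is a smooth datum. If $t_k\to t$, the corresponding data converge strongly, with uniform $C^3$ bounds on the obstacles. Let $\mathcal T$ be the set of those $t$ for which the datum is good. In the rest of the proof, $u$ denotes the solution at the parameter $t$ under consideration, and $u_k$ the solution at $t_k$.

\medskip\noindent\emph{$\mathcal T$ contains $0$.}
At $t=0$ the solution is radial. Since $N_u$ is connected, $\Lambda_u$ is a closed ball. Its radius is positive, since otherwise $u$ would be harmonic in $B_\rho$ and hence zero. In the annulus $N_u$ the function $u$ is harmonic, with negative radial derivative. Its $n-1$ tangential Hessian eigenvalues are therefore negative, and $D^2u$ is Lorentzian.

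\medskip\noindent\emph{$\mathcal T$ is closed.}
Let $t_k\in\mathcal T$ and $t_k\to t$. Proposition \ref{p:closed} gives property (b) at $t$, and the uniform thickness of $\Lambda_u$ and $\Lambda_k$. Property (a) follows from \eqref{e:equiv} and Proposition \ref{p:diffeo}.

\medskip\noindent\emph{$\mathcal T$ is open.}
Let $t\in\mathcal T$ and $t_k\to t$. By Proposition \ref{p:open}, the sets $\Lambda_k$ are uniformly thick for large $k$. Then (a) holds for large $k$, by \eqref{e:equiv} and Proposition \ref{p:diffeo}.

Suppose that (b) fails along a subsequence, at points $x_k\in N_k$ converging to some $x\in\overline{\Om_t}$. If $x\in N_u\cup\partial\Om_t$, the interior and boundary estimates for \eqref{e:pde} (see \cite[Chapters 6 and 13]{GT}) are uniform in $k$ near $x$, and give $D^2u_k(x_k)\to D^2u(x)$. This limit is Lorentzian, by (b) at $t$ or by \eqref{e:bdry}, which is a contradiction. If $x\in\Lambda_u$, then $\dist(x_k,\Lambda_k)\to0$ by Lemma \ref{l:conv}. By Lemma \ref{l:blow}, along a further subsequence,
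\[
 D^2u_k(x_k)\to D^2\psi_t(x)+\gamma\,\nu\otimes\nu .
\]
So $D^2u_k(x_k)$ is negative definite on $\nu^\perp$ for large $k$. It is then Lorentzian by Lemma \ref{l:lin}, again a contradiction.

\medskip
We conclude that $\mathcal T=[0,1]$.
\end{proof}

Every datum $(F,\Om,\psi)$ is a limit of smooth data. Indeed, choose convex sets $\Om_k\Subset\Om$ converging to $\Om$, whose boundaries are smooth with positive principal curvatures. With a standard mollifier $\varrho_\eps$, set
\begin{equation}\label{e:approx}
 F_k:=F,\qquad\psi_k:=\psi*\varrho_{\eps_k}-\frac{|x|^2}k,\qquad 0<\eps_k<\dist(\Om_k,\partial\Om).
\end{equation}
For large $k$ these are smooth data, and so they are good by Proposition \ref{p:good}. Under $(H3)$ they satisfy assumption (A) of Proposition \ref{p:closed}, and under $(H4)$ they satisfy (B).

\begin{proof}[Proof of Theorems \ref{t:main} and \ref{t:grad}]
Apply Proposition \ref{p:closed} to the data \eqref{e:approx}. This proves Theorem \ref{t:grad}, and shows that $\Lambda_u$ and the $\Lambda_k$ are uniformly thick. Under $(H3)$ it follows from \eqref{e:equiv} that $\Sing(u)=\emptyset$, and Theorem \ref{t:caff} gives the stated regularity of $\Gamma_u$. By Proposition \ref{p:diffeo}, $\Lambda_u$ is diffeomorphic to $\Lambda_k$ for large $k$, and hence to a closed ball.
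\end{proof}

\begin{proof}[Proof of Theorem \ref{t:rough}(ii)]
Estimate \eqref{e:thick} follows from case (B) of Proposition \ref{p:closed}. If $\Delta\psi$ is continuous, every blow-up $W$ at $x_0\in\Gamma_u$ solves $\Delta W=-\Delta\psi(x_0)\chi_{\{W>0\}}$. By \eqref{e:growth}, \eqref{e:nondeg} and \eqref{e:thick} it satisfies the assumptions of Lemma \ref{l:global}, so it is a half-space solution. The last assertion follows from Blank's theorem \cite{Bl}: for the Laplacian with a positive Dini continuous right-hand side, the free boundary is $C^1$ near every regular point.
\end{proof}

\section{Arbitrary concave obstacles and equilibrium measures}\label{s:conn}
Without uniform concavity, the argument of Step 4 above no longer shows that $\Lambda_u$ is the limit of the approximating coincidence sets. We get around this by first raising the obstacle.

\begin{proof}[Proof of Theorem \ref{t:rough}(i)]
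For small $t>0$, $(F,\Om,\psi+t)$ is a datum. Let $u^t$ be its solution, with coincidence set $\Lambda^t$ and non-coincidence set $N^t$. The characterization as a least supersolution gives $u\le u^t\le u+t$. Therefore
\begin{equation}\label{e:sand}
 \Lambda_u\subset\Lambda^t\subset\{u-\psi\le t\}.
\end{equation}
The function $z:=u+t-u^t$ is nonnegative, vanishes on $\Lambda_u$ and equals $t$ on $\partial\Om$. In $N^t\subset N_u$ it is a difference of two solutions of \eqref{e:pde}, so it solves a linear uniformly elliptic equation. Since $N^t$ is connected, $z>0$ in $N^t$.

Approximate $(F,\Om,\psi+t)$ by good data as in \eqref{e:approx}. Their coincidence sets are connected. Along a subsequence they converge, in the Hausdorff distance, to a compact connected set $E^t\subset\Lambda^t$. We claim that $\Gamma_u\subset E^t$.

Suppose that $x\in\Gamma_u\setminus E^t$. In a small ball $B$ around $x$ the approximating solutions satisfy \eqref{e:pde} for large $k$, and hence so does $u^t$. As $u$ is a supersolution, $z$ is a nonnegative supersolution in $B$ of a linear uniformly elliptic equation in divergence form. Since $z(x)=0$, the strong maximum principle gives $z\equiv0$ in $B$. But $B$ contains a point $y\in N_u$, and there $u^t(y)=u(y)+t>\psi(y)+t$. So $y\in N^t$ and $z(y)>0$, a contradiction.

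Every component of $\Lambda_u$ meets $\Gamma_u$, so the claim shows that $\Lambda_u\cup E^t$ is connected. By \eqref{e:sand}, these compact connected sets converge to $\Lambda_u$ in the Hausdorff distance as $t\to0$. Hence $\Lambda_u$ is connected.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:coulomb}]
Being convex and coercive, $V$ grows at least linearly. We use the following standard facts, see \cite[Chapter 2]{Ser}. The equilibrium measure $\mu$ exists, is unique and has compact support. Its potential $h:=g*\mu$ belongs to $C^{1,1}_{loc}(\R^n)$, and there is a constant $c_V$ such that $h\ge c_V-V$, with equality on $\operatorname{supp}\mu$. By the growth of $V$, the set $\Lambda:=\{h=c_V-V\}$ is compact.

As $|x|\to\infty$ we have $D^j(h-g)=O(|x|^{1-n-j})$ for $j=0,1,2$. Let $t$ be the value of $g$ on $\partial B_\rho$. For $\rho$ large, the set $\Om:=\{h>t\}$ contains $\Lambda$, and $\rho^{-1}\Om$ is bounded by a hypersurface $C^2$-close to the unit sphere. In particular $\Om$ is convex.

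The function $h-t$ vanishes on $\partial\Om$, is superharmonic, lies above $\psi:=c_V-V-t$, and is harmonic where it is larger than $\psi$. It is therefore the solution of \eqref{e:energy} with $F(\xi)=|\xi|^2$. Moreover $\psi<0$ on $\partial\Om$ and $\psi>0$ on $\Lambda$, so $(H1)$--$(H3)$ hold and Theorem \ref{t:main} applies to $\Lambda$. Finally, in the interior of $\Lambda$ the measure $\mu$ has density equal to a positive multiple of $\Delta V>0$. Since $\Lambda$ is the closure of its interior, $\operatorname{supp}\mu=\Lambda$.
\end{proof}

\end{document}
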